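# Improved Approximations for Coloring Unit Disk Graphs via Iterative Randomized Rounding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the coloring of unit disk graphs, a basic model of frequency assignment. The input is a set of points in the plane, and two points at distance at most 1 must receive different colors.

Our main result is a randomized algorithm that uses at most $\min\{2.38\,\omega,\ 1.91\,\chi_f\}$ colors whenever the clique number $\omega$ exceeds a constant. Here $\chi_f$ is the fractional chromatic number. The first bound lowers the leading coefficient in the bound $3\omega-2$ of Peeters (1991). The second improves the approximation ratio $2.05$ of da Fonseca and Dutta (2026) to $1.91$ asymptotically, and leads to an absolute ratio of $2$. We also answer their question whether $\chi/\chi_f$ is asymptotically larger than 1: it is.

The algorithm adapts the iterative randomized rounding that Kulik, Mnich and Shachnai developed for vector bin packing. It alternates between solving a configuration LP for the uncolored points and sampling a few color classes. The analysis rests on a new structural property that controls the cliques of a random subset of the points.

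## 1 Introduction

A *unit disk graph* $G$ is given by a finite set $V$ of $n$ points in the plane. Two points are adjacent if their distance is at most 1. We write $\omega$, $\chi_f$ and $\chi$ for the clique number, the fractional chromatic number and the chromatic number, so $\omega\le\chi_f\le\chi$. For $X\subseteq V$, the symbols $\omega(X)$ and $\chi_f(X)$ refer to the induced subgraph.

Coloring these graphs models the assignment of channels to transmitters of equal range [Hal80]. An *$\alpha$-approximation* uses at most $\alpha\chi$ colors, and an *asymptotic $\alpha$-approximation* uses at most $\alpha\chi+o(\chi)$ colors. As usual, the points are part of the input. Our algorithms always return a coloring within the stated bound, and they run in expected polynomial time.

Peeters [Pee91] proved that $\chi\le3\omega-2$. To our knowledge, it has remained open whether the coefficient 3 can be lowered. The corresponding approximation ratio of 3 was recently improved to $2.05$ by da Fonseca and Dutta [FD26].

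### 1.1 Our Contribution

Our main result improves both bounds.

**Theorem 1.1.** *There is a constant $\omega_0$ such that every unit disk graph with $\omega\ge\omega_0$ satisfies*
$$\chi\le\min\{2.38\,\omega,\ 1.91\,\chi_f\}.$$
*Such a coloring can be found in expected polynomial time.*

Combining this with the known treatment of bounded clique number gives a guarantee for all inputs.

**Theorem 1.2.** *There is a randomized $2$-approximation for coloring unit disk graphs that uses at most $1.91\chi+O(1)$ colors.*

Da Fonseca and Dutta leave open whether $\chi/\chi_f$ is asymptotically larger than 1. We show that it is, so the factor $1.91$ in Theorem 1.1 cannot be replaced by $1+o(1)$.

**Theorem 1.3.** *For every integer $N\ge1$ there is a unit disk graph with $\chi_f=30N$ and $\chi\ge\frac{61}{60}\chi_f$.*

| Reference | Bound on $\chi$ in terms of $\omega$ | Absolute ratio | Asymptotic ratio |
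|---|---|---|---|
| [Pee91, MBH+95, GSW98] | $3\omega-2$ | $3$ | $3$ |
| [FD26] | | $2.05$ | $2.0483$ |
| **This paper** | $2.38\,\omega$ for $\omega\ge\omega_0$ | $2$ | $1.91$ |

*Table 1: Earlier and new bounds for coloring unit disk graphs.*

### 1.2 Related Work

Clark, Colbourn and Johnson [CCJ90] showed that 3-colorability of unit disk graphs is NP-complete, which rules out an absolute ratio below $4/3$ unless P = NP. They also gave a polynomial-time algorithm for the clique number. Algorithms of ratio 3 appear in [Pee91, MBH+95, GSW98]. Malesińska, Piskorz and Weißenfels [MPW98] showed that $\chi/\omega$ can approach $3/2$ for large $\omega$.

Gerke and McDiarmid [GM01] proved the fractional bound $\chi_f\le(1+2/\sqrt3)\,\omega\approx2.155\,\omega$ by averaging over strips that induce perfect graphs. We use a weighted version of their strips.

The closest work is [FD26]. It samples color classes from a fractional coloring and colors the remaining points by a greedy sweep. This gives the ratio $1+\ln3+\varepsilon$, in the manner of the Round&Approx framework of Bansal, Caprara and Sviridenko [BCS10]. Reusing the sampled colors then lowers the ratio to $2.05$.

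Iterative randomized rounding was used for Steiner trees by Byrka et al. [BGRS13]. Kulik, Mnich and Shachnai [KMS23] showed that it improves on Round&Approx for vector bin packing. We take from [KMS23] the algorithmic scheme and the plan of the analysis: a structural lemma reduces a bound on the residual LP to a family of tests, and McDiarmid's inequality shows that the residual instance passes them. Our tests on pairs of points play the role of their *touched* configurations.

### 1.3 The Algorithm

A *configuration* is an independent set of points. For $X\subseteq V$, the configuration LP has a variable for each configuration $C\subseteq X$:
$$\mathrm{LP}(X):\qquad \min\sum_Cx_C\quad\text{subject to}\quad\sum_{C\ni v}x_C=1\ \ (v\in X),\qquad x\ge0 .$$
Its value is $\chi_f(X)$.

We solve this LP locally, using the shifted grids of Hochbaum and Maass [HM85]. Fix an integer $T\ge3$ and let $\delta=1/T$. A *window* is a square $[a,a+T-1)\times[b,b+T-1)$ with $a,b\in\mathbb Z$. Its *shift* is $(a\bmod T,\ b\bmod T)$. The following facts are immediate.

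- Each point lies in exactly $(T-1)^2$ windows, and each window meets at most $4T^2$ windows.
- Points in different windows of the same shift are not adjacent.
- Each clique lies in some window.
- The points of a window are covered by $2T^2$ cliques, given by cells of side $1/\sqrt2$.

By the last fact, a window has at most $2T^2\omega$ points, and its configurations have at most $2T^2$ points. Its LP therefore has polynomial size. The algorithm ignores windows that contain no points.

The number of samples is governed by an increasing function $g$ on $(0,1]$. Put
$$w=\frac{\sqrt3}2,\qquad \beta=1+\frac1w\approx2.1547,\qquad q=\frac23-\frac1{\pi w}\approx0.2991,$$
$$g(p)=\frac{\beta\,p}{1-q\,\frac{1-p}{2-p}}=\frac{\beta\,p\,(2-p)}{2-q-(1-q)p}. \tag{1}$$
Note that $g(1)=\beta$ and $g(p)\le2.54\,p$.

> **Algorithm 1: Iterative Randomized Rounding**
>
> **Parameters:** $\delta=1/T$, $J=\lceil T\ln T\rceil$ and $p_j=e^{-\delta j}$. For $1\le j\le J+1$, a rational $\zeta_j$ with $g(p_{j-1})+\delta^2\le\zeta_j\le g(p_{j-1})+2\delta^2$.
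>
> 1. Compute $\omega$ and $\chi^*=\max_W\chi_f(V\cap W)$. Set $z_j=\lceil\min\{\chi^*,\zeta_j\omega\}\rceil$, $\rho_j=\lceil\delta z_j/(T-1)^2\rceil$ and $S_0=V$.
> 2. For $j=1,\dots,J$:
>    - For each window $W$, find an optimal solution $x$ of $\mathrm{LP}(S_{j-1}\cap W)$.
>    - If its value exceeds $z_j$, then $W$ *fails in iteration $j$* and returns $\rho_j$ empty sets.
>    - Otherwise $W$ draws $\rho_j$ independent samples. Each sample is $C$ with probability $x_C/z_j$, and is empty with the remaining probability.
>    - For each shift and each $\ell\le\rho_j$, give one new color to the union of the $\ell$-th samples of the windows of that shift.
>    - Let $S_j$ be the set of points that are still uncolored.
> 3. Color $S_J$ with new colors by the greedy sweep. A window $W$ *fails in iteration $J+1$* if $\chi_f(S_J\cap W)>z_{J+1}$.

A point that receives several colors keeps any one of them. The output is always a proper coloring. Theorem 1.1 follows from the next statement.

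**Theorem 1.4.** *For every $\varepsilon>0$ there are $\delta$ and $\omega_0$ with the following property. If $\omega\ge\omega_0$, then an execution of Algorithm 1 in which no window fails can be found in expected polynomial time. The number of colors in such an execution is at most*
$$\int_0^1\min\{\chi_f,\ g(p)\,\omega\}\,\frac{dp}p+\varepsilon\omega .$$

### 1.4 Technical Contribution

Suppose that each point survives with probability $p$. If the clique number dropped to about $p\omega$, the bound of [GM01] would control the residual LP. This need not happen. Place $2r$ evenly spaced points on a circle of diameter slightly more than 1, so that only antipodal points are nonadjacent. The clique number is $r$, but a random subset has clique number about $(2p-p^2)r$. The graph has $2^r$ maximum cliques, and one of them fits the random choices.

We show that each point suffers from this effect in at most one direction. Almost all points can be grouped into short, nearly straight, convex *arcs*. A clique can be taken to contain consecutive points of an arc, unless it reaches a spot at distance 1 along the arc's inner normal. A random strip that contains the arc misses this spot with probability about $1-q$. When the strip does contain the spot, the loss is at most a factor $2-p$. This explains (1).

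The argument bounds only the *fractional* chromatic number of the residual graph. That is all iterative rounding needs. Since the LP is solved again in each iteration, the algorithm also benefits from the whole curve $g$, and not only from the worst ratio $g(p)/p$.

### 1.5 Organization

Section 2 collects the tools we use. Section 3 proves Theorems 1.4, 1.1 and 1.2 from a structural lemma and a concentration lemma. These two lemmas are proved in Sections 4 and 6, respectively. Section 5 proves Theorem 1.3, and Section 7 lists open questions.

## 2 Preliminaries

Constants hidden by $O_\delta(\cdot)$ depend only on $\delta$, and those hidden by $O(\cdot)$ are absolute.

### 2.1 Probability Space

Each LP is solved by a fixed deterministic algorithm that sees only $S_{j-1}\cap W$. Each sample is drawn using its own uniform random number. The numbers used by $W$ in iteration $j$ form the *seed* of $(W,j)$. Let $\mathcal F_j$ be the $\sigma$-algebra generated by the seeds of iterations $1,\dots,j$.

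Let $A_{W,j}$ be the event that no window meeting $W$ fails in iterations $1,\dots,j$. The event $A_{W,0}$ always holds. For $j\ge1$, failures in iteration $j$ are determined by $S_{j-1}$, so $A_{W,j}$ is $\mathcal F_{j-1}$-measurable.

Since $\omega\le\chi^*\le\chi_f\le3\omega$, we have
$$\delta^2\omega\le z_j\le3\omega. \tag{2}$$

### 2.2 McDiarmid's Bound and the Local Lemma

**Lemma 2.1** ([McD89]). *Let $Y$ be a function of $s$ independent random variables. Suppose that changing one variable changes $Y$ by at most $b$. Then $\Pr(Y-\mathbb EY>t)\le\exp(-2t^2/(sb^2))$ for all $t\ge0$.*

**Lemma 2.2** ([MT10]). *Consider $M$ events, each determined by some of finitely many independent random variables. Suppose that each event shares variables with at most $D\ge1$ others and has probability at most $1/(e(D+1))$. Repeatedly resampling the variables of an event that occurs yields an outcome in which none occurs. The expected number of resamplings is at most $M/D$.*

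### 2.3 Sweeps, Lenses and Strips

**Lemma 2.3** ([Pee91]). *Greedy coloring from left to right uses at most $3\omega(X)$ colors on any $X\subseteq V$.*

The *lens* of two points $u,v$ is the set of points within distance $|u-v|$ of both.

**Lemma 2.4** ([CCJ90]). *If $|u-v|\le1$, then any point set $Y$ in the lens of $u,v$ is a union of two cliques. By König's theorem, $Y$ can therefore be partitioned into $\omega(Y)$ independent sets, each of size 1 or 2.*

**Lemma 2.5** ([GSW98, GM01]). *Let $X$ lie in parallel open strips of width $w$, separated by gaps of width 1. Give each $v\in X$ a weight $y_v\ge0$, and suppose that every clique has weight at most $z$. Then there are nonnegative weights on the independent subsets of $X$, of total at most $z$, that cover each $v$ to extent at least $y_v$.*

*Proof.* No edge joins two strips. Two nonadjacent points of one strip differ by more than $1/2$ in the direction of the strip. Hence nonadjacency, oriented along the strip, is transitive. The graph is thus a disjoint union of complements of comparability graphs, so it is perfect. The conclusion holds for every perfect graph [Lov72]. ∎

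## 3 Improved Asymptotic Approximation for Unit Disk Graphs

Let $\lambda=\delta^2/40$, and note that $\lambda<0.01$.

**Definition 3.1.** A *test* in a window $W$ is a family $\mathcal T$ of pairwise disjoint subsets of $V\cap W$, each of size 1 or 2. Its members are called *blocks*. A set $S$ *passes $\mathcal T$ at level $p$* if
$$|\{B\in\mathcal T:B\cap S\ne\emptyset\}|\le\sum_{B\in\mathcal T}\bigl(1-(1-p)^{|B|}\bigr)+\lambda\omega .$$

The first lemma says that subexponentially many tests control the residual LP.

**Lemma 3.2 (Structural Property).** *For every $\delta$ and every $\gamma>0$, the following holds when $\omega$ is large enough in terms of $\delta$ and $\gamma$. Each window $W$ has a family of at most $e^{\gamma\omega}$ tests such that, for every $p\in(0,1]$ and every $S\subseteq V$ that passes all of them at level $p$,*
$$\chi_f(S\cap W)\le(g(p)+\delta^2)\,\omega .$$

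The second says that any fixed test is passed with very high probability.

**Lemma 3.3.** *There is $c>0$, depending only on $\delta$, such that the following holds when $\omega$ is large enough in terms of $\delta$. For every window $W$, every test $\mathcal T$ in $W$ and every $0\le j\le J$,*
$$\Pr\bigl(A_{W,j}\text{ holds and }S_j\text{ does not pass }\mathcal T\text{ at level }p_j\bigr)\le e^{-c\omega}.$$

### 3.1 Proof of Theorem 1.4

For $1\le j\le J+1$, let $E_{W,j}$ be the event that $A_{W,j-1}$ holds and $W$ fails in iteration $j$. If any window fails, then the earliest failure gives one of these events.

**Claim 3.4.** *For large $\omega$, we have $\Pr(E_{W,j})\le e^{-c\omega/2}$.*

*Proof.* We always have $\chi_f(S_{j-1}\cap W)\le\chi^*$. So if $W$ fails in iteration $j$, then
$$\chi_f(S_{j-1}\cap W)>\zeta_j\omega\ge(g(p_{j-1})+\delta^2)\,\omega .$$
Take the tests of Lemma 3.2 with $\gamma=c/2$. The set $S_{j-1}$ violates one of them at level $p_{j-1}$. These tests do not depend on the execution, so Lemma 3.3 and a union bound give the claim. ∎

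The set $S_j\cap W$ is determined by two things: the sets $S_{j-1}\cap W'$ for the windows $W'$ meeting $W$, and the seeds of these windows in iteration $j$. By induction, $E_{W,j}$ depends only on seeds of windows within distance $O(JT)$ of $W$. Each event therefore shares seeds with at most $D=O_\delta(1)$ others.

There are $O_\delta(n)$ events, and all can be evaluated in polynomial time by running the algorithm. For large $\omega$, Claim 3.4 and Lemma 2.2 give an execution without failures in expected polynomial time.

We now count its colors. Let $I$ denote the integral in the theorem, and note that $I\le2.54\,\omega$. Iteration $j$ uses
$$T^2\rho_j\le(1-\delta)^{-2}\delta z_j+T^2$$
colors. The function $\phi(t)=\min\{\chi_f,\ g(e^{-t})\omega\}$ is nonincreasing, and $\int_0^\infty\phi(t)\,dt=I$. Using $J\le\delta^{-2}$, we get
$$\delta\sum_{j=1}^Jz_j\le\delta\sum_{j=1}^J\bigl(\phi(\delta(j-1))+2\delta^2\omega+1\bigr)\le I+\delta\beta\omega+2\delta\omega+J .$$

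Every clique of $S_J$ lies in a window, and no window fails in iteration $J+1$. Since $p_J\le\delta$, it follows that $\omega(S_J)\le z_{J+1}\le4\delta\omega+1$. By Lemma 2.3, the sweep uses at most $12\delta\omega+3$ colors.

The total is $I+O(\delta)\,\omega+O_\delta(1)$. Choosing first $\delta$ and then $\omega_0$ proves the theorem. ∎

### 3.2 Approximation Ratios

*Proof of Theorem 1.1.* Integrating (1) gives
$$H(x):=\int_0^x\frac{g(p)}p\,dp=\beta\left[\frac x{1-q}+\frac q{(1-q)^2}\ln\Bigl(1-\frac{(1-q)x}{2-q}\Bigr)\right].$$
Numerically, $H(1)<2.378$, $H(0.41)<1.0177$ and $\ln(1/0.41)<0.8917$. Hence $I\le H(1)\,\omega<2.378\,\omega$. Splitting the integral at $0.41$ also gives
$$I\le H(0.41)\,\omega+\ln(1/0.41)\,\chi_f<1.9094\,\chi_f .$$
Apply Theorem 1.4 with $\varepsilon=0.0005$. ∎

*Proof of Theorem 1.2.* If $\omega\ge\omega_0$, use Theorem 1.1. Otherwise we use slabs, as in [FD26].

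Each slab $[i,i+1)\times\mathbb R$ can be colored optimally by dynamic programming from bottom to top. A state is a coloring of the points in the last unit of height. There are at most $4\omega$ such points and at most $3\omega$ colors are needed, so the number of states is bounded by a constant.

Use one palette for the even slabs and another for the odd slabs. This takes at most $2\chi\le6\omega_0$ colors. ∎

## 4 The Structural Property

In this section we prove Lemma 3.2. Fix a window $W$ and let $X=V\cap W$, so that $|X|\le2T^2\omega$.

The lemma concerns only the graph on $X$, so we may change its drawing. Shrink $X$ slightly so that no distance equals 1, and then perturb it. This leaves the graph unchanged. We may thus assume that $X$ lies in a square of side $T$, that its points have distinct first coordinates, and that no three are collinear.

### 4.1 Arcs

Let $m\ge3$ be a constant, to be chosen below.

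**Definition 4.1.** An *arc* is a sequence $a_1,\dots,a_m$ of points of $X$ with three properties:

1. Its diameter is less than $\lambda$.
2. For some unit vector $\tau$, every vector $a_j-a_i$ with $i<j$ makes an angle of at most $\lambda$ with $\tau$.
3. The triples $a_i,a_j,a_l$ with $i<j<l$ all turn left or all turn right.

The *normal* $\nu$ of the arc is $\tau$ rotated by $90^\circ$ in the direction of the turns. An *interval* of the arc is a possibly empty set of consecutive terms.

Arcs are found by the classical argument of Erdős and Szekeres [ES35].

**Lemma 4.2.** *All but a bounded number of points of $X$ can be partitioned into arcs. The bound depends only on $\delta$ and $m$.*

*Proof.* Cut the square into $O_\delta(1)$ cells of diameter less than $\lambda$. Divide the directions pointing to the right into $\lceil\pi/\lambda\rceil$ sectors, each of angle at most $\lambda$.

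Within a cell, order the points from left to right. Label each triple $a<a'<a''$ by its orientation and by the sector of $a'-a$. By Ramsey's theorem for triples, there is $R=R(\delta,m)$ such that any $R$ points of the cell contain $m+1$ points whose triples all have the same label. The first $m$ of these form an arc.

Remove arcs until each cell has fewer than $R$ points left. ∎

The next lemma shows that an arc behaves irregularly in only one direction.

**Lemma 4.3.** *Let $a_1,\dots,a_m$ be an arc with normal $\nu$, and let $b$ satisfy $|b-(a_1+\nu)|>3\lambda$. Then the points of the arc within distance 1 of $b$ form an interval.*

*Proof.* Suppose that $i<j<l$, that $|a_i-b|\le1$ and $|a_l-b|\le1$, and that $|a_j-b|>1$. Put $z=b-a_j$. Then $1<|z|\le1+\lambda$. Both $a_i$ and $a_l$ are closer to $b$ than $a_j$ is, so
$$\langle z,\ a_j-a_i\rangle<0<\langle z,\ a_l-a_j\rangle .$$

By symmetry, assume that the arc turns left. Measure angles counterclockwise from $\tau$. The vectors $a_j-a_i$ and $a_l-a_j$ then have angles $-\lambda\le\theta_1<\theta_2\le\lambda$. The two inequalities place the angle of $z$ in $(\theta_1+\pi/2,\ \theta_2+\pi/2)$.

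Thus $z$ makes an angle of at most $\lambda$ with $\nu$, and so $|z-\nu|\le2\lambda$. It follows that $|b-(a_1+\nu)|\le2\lambda+|a_j-a_1|\le3\lambda$, a contradiction. ∎

### 4.2 Construction of the Tests

Fix the arcs given by Lemma 4.2. Let $\mathcal U$ be the family of sets obtained by choosing one interval from each arc and taking the union. An arc has at most $m^2$ intervals, so
$$|\mathcal U|\le(m^2)^{|X|/m}\le\exp\Bigl(\frac{4T^2\ln m}m\,\omega\Bigr).$$

We use two kinds of tests.

- For each $U\in\mathcal U$, the test $\mathcal T_U$ has the points of $U$ as singleton blocks.
- For each $U\in\mathcal U$ and $u,v\in X$ with $|u-v|\le1$ (possibly $u=v$), let $Y_{U,u,v}$ be the set of points of $X\setminus U$ that lie in the lens of $u,v$ and are adjacent to all of $U$. The test $\mathcal T_{U,u,v}$ is a partition of this set into $\omega(Y_{U,u,v})$ independent blocks, as in Lemma 2.4.

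There are at most $(1+|X|^2)\,|\mathcal U|$ tests. Choose $m$ so that $4T^2\ln m/m\le\gamma/2$. For large $\omega$, there are then at most $e^{\gamma\omega}$ tests, and at most $\lambda\omega$ points lie outside the arcs.

### 4.3 Correctness

Let $S$ pass all the tests at level $p$. Put $L=1+w$. Choose a unit vector $e$ and an offset $t\in[0,L)$, uniformly and independently. They define the strips
$$\{x:\ 0<\langle x,e\rangle-t-iL<w\},\qquad i\in\mathbb Z .$$

For an arc with first point $a_1$ and normal $\nu$, let $h=(\langle a_1,e\rangle-t)\bmod L$. We classify the arc as follows.

- It is *inside* if $\lambda\le h\le w-\lambda$. In this case the whole arc lies in one strip.
- It is *exposed* if it is inside and $-3\lambda\le h+\langle\nu,e\rangle\le w+3\lambda$.
- It is *shielded* if it is inside and not exposed.

If an arc is shielded, then every point $b$ of its strip satisfies the hypothesis of Lemma 4.3.

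Give weight $y_v=1$ to the points of $S$ on shielded arcs, and weight $y_v=1/(2-p)$ to the points of $S$ on exposed arcs. All other points get weight 0.

**Claim 4.4.** *For every choice of $e$ and $t$, every clique has weight at most $(p+2\lambda)\,\omega$.*

*Proof.* Let $Q$ be a clique whose points have positive weight. Then $Q\subseteq S$, and $Q$ lies in a single strip. Write $Q=Q_1\cup Q_2$, where $Q_1$ lies on shielded arcs and $Q_2$ lies on exposed arcs.

Process the shielded arcs that meet $Q$ one at a time. For each arc, add to the current clique all points of the arc between its first and last points in the clique. Every point $b$ of the current clique lies in the strip and is within distance 1 of those two points. By Lemma 4.3, $b$ is within distance 1 of all the added points. The added points are also adjacent to one another. So the set remains a clique in the same strip.

At the end we have a clique $U\cup Q_2$, where $U\in\mathcal U$, $Q_1\subseteq U$ and $U\cap Q_2=\emptyset$. Since $S$ passes $\mathcal T_U$,
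$$|Q_1|\le|S\cap U|\le p|U|+\lambda\omega. \tag{3}$$
If $Q_2$ is empty, the claim follows because $|U|\le\omega$.

Otherwise, let $u,v\in Q_2$ attain the diameter of $Q_2$. Then $Q_2\subseteq Y:=Y_{U,u,v}$. Each block of $\mathcal T_{U,u,v}$ is independent, so it contains at most one point of $Q_2$. There are $\omega(Y)$ blocks, each of size at most 2, and $S$ passes this test. Hence
$$|Q_2|\le p(2-p)\,\omega(Y)+\lambda\omega. \tag{4}$$

The union of $U$ with any clique of $Y$ is a clique, so $|U|+\omega(Y)\le\omega$. By (3) and (4),
$$|Q_1|+\frac{|Q_2|}{2-p}\le p\bigl(|U|+\omega(Y)\bigr)+2\lambda\omega\le(p+2\lambda)\,\omega. \qquad∎$$

Let
$$\mu=\frac p{g(p)}=\frac wL\Bigl(1-q\,\frac{1-p}{2-p}\Bigr),$$
and note that $0.39\le\mu\le1$.

**Claim 4.5.** *Every point $v\in S$ that lies on an arc satisfies $\mathbb E[y_v]\ge\mu-2\lambda$.*

*Proof.* Given $e$, the value $h$ is uniform in $[0,L)$. The arc is therefore inside with probability $(w-2\lambda)/L$. Given $e$, it is exposed with probability at most
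$$\frac{(w-|\langle\nu,e\rangle|)^++3\lambda}L .$$
Since $w=\sin(\pi/3)$,
$$\mathbb E\,(w-|\langle\nu,e\rangle|)^+=\frac2\pi\int_0^{\pi/3}(w-\sin\theta)\,d\theta=\frac{2w}3-\frac1\pi=wq .$$
Exposure lowers the weight from 1 by $\frac{1-p}{2-p}\le\frac12$. Therefore
$$\mathbb E[y_v]\ge\frac{w-2\lambda}L-\frac{1-p}{2-p}\cdot\frac{wq+3\lambda}L\ge\mu-\frac{3.5\lambda}L\ge\mu-2\lambda. \qquad∎$$

For each choice of $e$ and $t$, apply Lemma 2.5 with the bound of Claim 4.4. Only finitely many weight vectors occur, and we average the resulting covers. This gives independent sets of total weight at most $(p+2\lambda)\omega$. By Claim 4.5, they cover every point of $S$ on an arc to extent at least $\mu-2\lambda$.

Divide the weights by $\mu-2\lambda$, and give each point outside the arcs its own color. We obtain
$$\chi_f(S\cap W)\le\Bigl(\frac{p+2\lambda}{\mu-2\lambda}+\lambda\Bigr)\omega\le\Bigl(\frac p\mu+\frac{4\lambda}{0.39\cdot0.37}+\lambda\Bigr)\omega\le(g(p)+40\lambda)\,\omega .$$
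Since $40\lambda=\delta^2$, this proves Lemma 3.2. ∎

## 5 A Lower Bound for the Configuration LP

We now prove Theorem 1.3. The construction enforces equalities through a cycle of inequalities, in the spirit of the hardness proof for circular-arc coloring [GJMP80].

Take the triangulation of the projective plane with 6 vertices, 15 edges and 10 faces. Let $F$ be the tripartite graph whose nodes are these vertices, edges and faces, with adjacency given by containment. The graph $F$ has 90 edges, 30 between each pair of parts. Its triangles are the 60 flags (vertex, edge, face), and each edge of $F$ lies in exactly two flags. Each node has equally many neighbors in the two other parts.

**Claim 5.1.** *The edges of $F$ cannot be partitioned into triangles.*

*Proof.* Suppose they can. Then for each face $f$ and each side of $f$, exactly one chosen flag contains both. Direct that side, within $f$, away from the vertex of this flag.

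Each vertex of $f$ lies in exactly one chosen flag together with $f$, so the three sides form a directed cycle. Each incident vertex–edge pair lies in exactly one chosen flag, so the two faces at an edge direct it oppositely. This orients the projective plane, which is impossible. ∎

Take $N$ disjoint copies of $F$, and call the three parts of their union $P_0,P_1,P_2$, with indices modulo 3. Number the nodes by distinct integers $\varphi(\cdot)$, so that earlier copies get smaller numbers.

Let $c_0,c_1,c_2$ be the corners of an equilateral triangle of side 1, and put $e_i=c_{i+1}-c_i$. Represent each edge $(x,y)\in P_i\times P_{i+1}$ by the point $c_i+\xi d$, where $\xi>0$ is small and $d$ is determined by
$$\langle d,e_{i-1}\rangle=\varphi(x),\qquad\langle d,e_i\rangle=\varphi(y)-\tfrac12 .$$

The points near each corner form a clique of size $30N$. The distance between the points representing $(x,y)\in P_i\times P_{i+1}$ and $(y',z)\in P_{i+1}\times P_{i+2}$ is
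$$1+\xi\bigl(\varphi(y')-\varphi(y)+\tfrac12\bigr)+O_N(\xi^2).$$
For small enough $\xi$, they are nonadjacent exactly when $\varphi(y)\le\varphi(y')$.

Every flag is thus an independent triple. Giving weight $1/2$ to each flag shows that $\chi_f=30N$.

Independent sets have at most three points. An independent triple $(x,y),(y',z),(z',x')$ satisfies
$$\varphi(y)\le\varphi(y'),\qquad\varphi(z)\le\varphi(z'),\qquad\varphi(x')\le\varphi(x). \tag{5}$$
Following these inequalities around the cycle shows that its three points come from the same copy of $F$.

Suppose that the 90 points of one copy were partitioned into 30 independent triples. Sum each inequality of (5) over these triples. The two sides have equal sums, because each node has equally many neighbors in the two other parts. So all the inequalities are equalities, and all the triples are flags. This contradicts Claim 5.1.

An optimal coloring therefore has at most $29N$ classes of size three. Hence $90N\le2\chi+29N$, which gives $\chi\ge\frac{61}2N=\frac{61}{60}\chi_f$. ∎

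## 6 Basic Probabilistic Tools

It remains to prove Lemma 3.3. Fix $W$, $\mathcal T$ and $j$. For $0\le i\le j$, let $r_i=e^{-\delta(j-i)}$ and define
$$\Phi_i=\sum_{B\in\mathcal T}\Bigl(1-\prod_{v\in B}\bigl(1-r_i\mathbb 1_{v\in S_i}\bigr)\Bigr).$$
Then $\Phi_0=\sum_B(1-(1-p_j)^{|B|})$, and $\Phi_j$ is the number of blocks that meet $S_j$. We need to bound the probability that $A_{W,j}$ holds and $\Phi_j>\Phi_0+\lambda\omega$. The case $j=0$ is trivial.

Fix $1\le i\le j$, and condition on an outcome of $\mathcal F_{i-1}$ in which $A_{W,i}$ holds. The samples of iteration $i$ are then independent. Write $z=z_i$ and $K=(T-1)^2\rho_i$, so that $\delta z\le K\le\delta z+T^2$.

**Survival probabilities.** A point $v\in S_{i-1}\cap W$ can appear in exactly $K$ samples, and it appears in each with probability exactly $1/z$. Hence
$$\Pr(v\in S_i)=(1-1/z)^K\le e^{-\delta}. \tag{6}$$

Now let $u,v\in S_{i-1}\cap W$ be distinct, and let $s$ be the number of samples drawn by windows that contain both. Each of these samples misses both points with probability at least $1-2/z$. Using (2),
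$$\Pr(u,v\in S_i)\ge(1-2/z)^s(1-1/z)^{2(K-s)}\ge(1-2/z)^K\ge e^{-2\delta}-O_\delta(1/\omega). \tag{7}$$

**The expected change.** A block $\{v\}$ contributes $r_i\mathbb 1_{v\in S_i}$ to $\Phi_i$. A block $\{u,v\}$ contributes
$$r_i\mathbb 1_{u\in S_i}+r_i\mathbb 1_{v\in S_i}-r_i^2\,\mathbb 1_{u,v\in S_i}.$$
We have $r_ie^{-\delta}=r_{i-1}$. By (6) and (7), the expected contribution of each block exceeds its contribution to $\Phi_{i-1}$ by at most $O_\delta(1/\omega)$. There are at most $2T^2\omega$ blocks, so
$$\mathbb E[\Phi_i]\le\Phi_{i-1}+O_\delta(1).$$

**Concentration.** The value $\Phi_i$ depends on at most $4T^2\rho_i=O_\delta(\omega)$ samples. Changing one sample changes the status of at most $4T^2$ points, and each point changes $\Phi_i$ by at most 1. By Lemma 2.1, there is $c'>0$, depending only on $\delta$, such that for large $\omega$
$$\Pr(\Phi_i>\Phi_{i-1}+\lambda\omega/J)\le e^{-c'\omega}.$$

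Finally, $A_{W,j}$ implies $A_{W,i}$ for every $i\le j$. If $\Phi_j>\Phi_0+\lambda\omega$, then some increment exceeds $\lambda\omega/J$. The probability in Lemma 3.3 is therefore at most $Je^{-c'\omega}$. For large $\omega$ this is at most $e^{-c\omega}$ with $c=c'/2$. ∎

## 7 Discussion

We have shown that the coefficient 3 in Peeters' bound is not asymptotically optimal, and that unit disk graphs admit an asymptotic approximation ratio below 2. We do not determine the optimal constants. For large clique number, the worst-case ratio $\chi/\omega$ lies between $3/2$ and $2.38$, and the worst-case ratio $\chi/\chi_f$ lies between $61/60$ and $1.91$.

The threshold $\omega_0$ comes from Ramsey's theorem and is very large. We obtain no improvement on $3\omega-2$ for small $\omega$. Bounded clique number is also the only remaining obstacle to an absolute ratio below 2.

The gap between $2.38$ and the fractional constant $1+2/\sqrt3$ of [GM01] is due to exposed arcs. The algorithm may color one point of an antipodal pair and leave the other. In two-dimensional vector packing, [KMS23] handles pairs of items with an initial matching phase. It would be interesting to know whether a similar phase yields $\chi\le(1+2/\sqrt3+o(1))\,\omega$.
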